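\documentclass[10pt, reqno]{amsart}
\usepackage{amssymb,latexsym}

\newtheorem{lemma}{Lemma}
\newtheorem{cor}{Corollary}
\newtheorem*{Th}{Theorem}

\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\G}{\Gamma}
\newcommand{\C}{\mathcal{C}}
\newcommand{\T}{\mathcal{T}}

\begin{document}

\title{Lifting solutions of equations from free Burnside groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
To solve the lifting problem of Coulon and Sela for arbitrary finite systems of equations, we prove that every solution in a free Burnside group of large odd exponent comes from a solution in an iterated root extension of the free group. The exponent need only be exponentially large in the length of the system, and the same holds for periodic quotients of torsion-free hyperbolic groups.
\end{abstract}
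\maketitle

\section{Introduction}

Recall that $\G^n$ denotes the subgroup generated by all $n$th powers in a group $\G$, and that $B(m,n)=F_m/F_m^n$ is the free Burnside group of rank $m$ and exponent $n$. If $\G$ is a noncyclic torsion-free hyperbolic group and $n$ is large and odd, then $\G/\G^n$ is an infinite direct limit of hyperbolic groups \cite{NA68}, \cite{O91}, \cite{DG08}. It is much less clear which properties of hyperbolic groups survive in the limit. Ivanov and Storozhev \cite{IS} constructed a relatively free group that is a limit of hopfian hyperbolic groups but is not hopfian, and they recorded the corresponding question for $B(m,n)$ as open. For torsion-free hyperbolic groups, the Hopf property comes from Sela's analysis \cite{S99} of homomorphisms into them, that is, of solutions of equations.

Coulon and Sela \cite{CSe} began the study of equations in $\G/\G^n$. Their guiding question is whether, for a fixed group $L$ and large odd $n$, every homomorphism $L\to\G/\G^n$ lifts to $\G$. This can fail, because roots can be extracted in a periodic group. For instance, $x^2y^2=z^2$ has noncommuting solutions in $B(2,n)$, but none in a free group. They proved that homomorphisms with nonabelian image do lift if no quotient of $L$ has an essential root splitting, and they singled out root splittings as a major difficulty in describing the solutions of an arbitrary system. Their critical exponent is obtained by a compactness argument.

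In this article we treat all finite systems, with coefficients, and give an explicit bound. Fix a noncyclic torsion-free hyperbolic group $\G$ with a finite symmetric generating set $S$, and let $|\gamma|$ denote word length. For $T,\ell\ge1$, a {\em $(T,\ell)$-system} consists of at most $T$ equations $u_1u_2u_3=1$, where each $u_i$ is an unknown, the inverse of an unknown, or an element of $\G$ of length at most $\ell$. Every finite system over $\G$ takes this form after adding unknowns.

An {\em $N$-tower} is a group $H$ with a chain
$$
\G=H_0\le H_1\le\dots\le H_r=H,\qquad H_{i+1}=H_i*_{\la c_i\ra}M_i ,
$$
where $c_i\in H_i$ has infinite order and $M_i$ is an abelian group that contains $\la c_i\ra$ with index at most $N$. The tower is {\em $n$-admissible} if each $M_i$ is equipped with a homomorphism $\mu_i:M_i\to\Z/n\Z$ such that $\mu_i(c_i)=1$. In this case the projection $\pi:\G\to\G/\G^n$ extends to $H$ by the rule $\pi(x)=\pi(c_i)^{\mu_i(x)}$ for $x\in M_i$. Thus solutions in $H$ give solutions in $\G/\G^n$. Our main result says that there are no others.

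\begin{Th}
There is a constant $n_0=n_0(\G,S)$ with the following property. Let $n\ge n_0\,\ell\,2^{11T}$ be odd. Then every solution of a $(T,\ell)$-system in $\G/\G^n$ is the image under $\pi$ of a solution in an $n$-admissible $27^T$-tower.
\end{Th}

Exponential dependence on $T$ is necessary. Indeed, for $1\ne\gamma\in S$, repeated squaring expresses the relation $\gamma^n=1$ by a system with $T=O(\log n)$ and $\ell=1$, and this system has no solution in a tower.

For a set of primes, let $A\subseteq\Q$ be the ring obtained by inverting them. Write $\G^A$ for the {\em $A$-completion} of $\G$, the universal group over $\G$ with unique $q$th roots for all primes $q$ in the set. The group $F_m^{\Q}$ is the free $\Q$-group. In the first two corollaries, $\Sigma$ is a $(T,\ell)$-system, $N=27^T$, and $n\ge n_0\ell2^{11T}$ is odd.

\begin{cor}\label{C1}
Whether $\Sigma$ is solvable in $\G/\G^n$ depends only on $\gcd(n,N!)$. In particular, for every finite system, the set of odd exponents for which it is solvable is eventually periodic.
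\end{cor}

\begin{cor}\label{C2}
If $n$ is coprime to $N!$, then every solution of $\Sigma$ in $\G/\G^n$ lifts to $\G^{\Z[1/N!]}$. Moreover, $\Sigma$ is solvable in $\G/\G^n$ if and only if it is solvable in $\G^{\Q}$. Consequently, there is an algorithm that decides whether a finite system over $\G$ is solvable in $\G/\G^p$ for all large primes $p$.
\end{cor}

\begin{cor}\label{C3}
An existential sentence with parameters in $F_m$, $m>1$, holds in $F_m^{\Q}$ if and only if it holds in $B(m,p)$ for infinitely many primes $p$, and if and only if it holds in $B(m,p)$ for all but finitely many primes $p$.
\end{cor}

The proof goes through the hyperbolic groups that approximate $\G/\G^n$, one at a time. At each step the equations are cut along long powers of the new relators. This leaves a linear system for the exponents and a new system over the preceding group, with no more triangles than before. The count of triangles, with cyclic groups allowed at their vertices, is modelled on Delzant's invariant \cite{D96}, \cite{DP01}. The pigeonhole choice of a threshold is in the spirit of Rips and Sela \cite{RS95}. Lemma~\ref{L2} is a form of a standard property of rotating families \cite{DGO}, and Lemma~\ref{L5} is a form of the rectification principle \cite{BLR}.

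In Sect.~2 we recall the approximating groups and set up the induction. Sect.~3 contains the lemmas that make up the inductive step. The Theorem and its corollaries are derived in Sect.~4.

\section{Inductive Construction}

Fix $T$, $\ell$ and an odd $n\ge n_0\ell2^{11T}$, and put $N=27^T$, $B=\G/\G^n$. Constants implied by $O(\cdot)$ depend only on $\G$ and $S$. The number $n_0$ is chosen last. We write $(x|y)_v$ for the Gromov product based at $v$, and $\mathrm{B}(v,r)$ for a ball.

We use the Delzant--Gromov construction \cite{DG08} in the form given by Coulon \cite[Proposition 7.1 of the arXiv version]{C14}; see also \cite[Proposition 10.1]{CSt} and \cite[Theorem 4.12]{CSW}. It provides absolute constants $\delta>0$ and $\rho$, where we may take $\rho\ge10^{10}\delta$, and epimorphisms
$$
\G=G_0\to G_1\to G_2\to\cdots
$$
with direct limit $B$. For every $k$, the groups $G=G_k$ and $\bar G=G_{k+1}=G/K$ have the following properties.

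\begin{enumerate}
\item[(D1)] $G$ is hyperbolic. Its elementary subgroups are cyclic, either infinite or of order dividing $n$. Its finite subgroups embed in $B$.

\item[(D2)] $G$ acts on a space $X$ with a base point $o$. Every point of $X$ is within $\rho/100$ of $Go$, and $|o-\gamma o|\le\rho/100$ for $\gamma\in S$. The kernel $K$ is generated by the $n$th powers of the members of a family $\C$, which consists of finitely many conjugacy classes of maximal infinite cyclic subgroups. To each $C=\la c\ra\in\C$ there corresponds, equivariantly, a subspace $Y_C\subseteq X$ with stabilizer $C$. For $y\in Y_C$, the map $j\mapsto c^jy$ is a quasi-isometry from $\Z$ to $Y_C$, taken with its length metric, with constants $O(1)$.

\item[(D3)] Let $\dot X$ be obtained from $X$ by attaching a hyperbolic cone of radius $\rho$ along each $Y_C$, and let $\bar X=\dot X/K$. Both spaces are $\delta$-hyperbolic. The space $\bar X$ is proper and geodesic, and $\bar G$ acts on it properly and cocompactly. In both spaces, apexes are at least $2\rho$ apart and are at distance $\rho$ from (the image of) $X$. If $v$ is an apex of $\dot X$, then $\mathrm{B}(v,\rho/4)$ carries the metric of its cone.

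\item[(D4)] If $v$ is the apex over $Y_C$, then its image $\bar v$ has stabilizer $\bar C=C/\la c^n\ra$, and $\mathrm{B}(\bar v,\rho/2)$ is isometric to $\mathrm{B}(v,\rho/2)/\la c^n\ra$. Away from the apexes, $K$ acts freely and $\dot X\to\bar X$ is a locally isometric covering. This map is an isometry from $\mathrm{B}(x,\rho/20)$ onto $\mathrm{B}(\bar x,\rho/20)$ whenever $x$ is at distance at least $\rho/10$ from all apexes.
\end{enumerate}

It matters that the constants in (D2) do not depend on $k$ or $n$. In the cited proposition, the rescaling factor and the bounds on translation lengths depend on an auxiliary integer $n_1$, and any odd $n\ge n_1$ is allowed. We fix $n_1$ in terms of $\G$ and $S$, so large that the rescaling factor is at most $1/200$. The space $X$ of each step is the rescaled space $\bar X$ of the preceding step, and coning adds at most $\rho$ to the distance from an orbit. Hence the bounds involving $o$ hold at every step once the first space is scaled small enough.

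A point of the cone over $Y$ has the form $(y,r)$, where $r$ is its distance from the apex and $y\in Y$ is its {\em direction}. Let $r,r'>0$. If $|y-y'|<\pi\sinh\rho$, then the distance from $(y,r)$ to $(y',r')$ is less than $r+r'$. Otherwise it equals $r+r'$, and a geodesic between these points must pass through the apex \cite[Chapter I.5]{BH}. Since $\dot X$ is only known to be a length space, we call a path in it {\em almost geodesic} if its length exceeds the distance between its endpoints by at most $\delta$.

We next define angles. Choose a representative $C=\la c\ra$ of each conjugacy class in $\C$ so that $Y_C$ contains a point $y_C$ within $\rho/100$ of $o$. Identify the $g$-translate of the apex over $Y_C$ with the coset $gC$ in the case of $\dot X$, and with $g\bar C$ in the case of $\bar X$.

Let $v$ be an apex of either space. Let $x$ be a point with $|x-v|\ge300\delta$, or a point of $\partial\bar X$. On an almost geodesic path from $v$ to $x$, take the point at distance $50\delta$ from $v$. Choose an element $p_v(x)$ of the coset $v$ so that $p_v(x)y_C$ is within $O(1)$ of the direction of that point. By hyperbolicity and the description of the cone, any two choices differ by $c^j$ with $j=O(1)$.

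A nontrivial subgroup of the stabilizer of $v$ contains a rotation by at least $n/3$ steps, so it cannot fix $x$. We may therefore choose $p_v(x)$ equivariantly. Put
$$
\angle_v(x,y)=\min\{|j| : p_v(y)=p_v(x)c^j\}.
$$
These angles are symmetric and invariant, and they satisfy the triangle inequality.

Finally, we formulate the statement to be proved by induction. Let $G$ be any of the groups $G_k$. Choose a representative, with a generator, of each conjugacy class of maximal infinite cyclic subgroups of $G$. A {\em vertex} of $G$ is a left coset $gC$, where $C$ is either trivial (an {\em ordinary} vertex) or one of these representatives (an {\em ideal} vertex). A {\em frame} at a vertex $x$ is a pair $(x,g)$ with $g\in x$. We denote the unique frame at $\{g\}$ simply by $g$. By (D1), the representatives are malnormal and $G$ has no involutions. Hence $G$ acts freely on ordered pairs of distinct vertices and never interchanges two vertices.

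A {\em triangle} is a set of three vertices. A {\em lifting} of a $G$-invariant set $\T$ of triangles consists of an $n$-admissible $N$-tower $H$ and an $H$-valued function $\sigma$ on ordered pairs of frames, such that the following hold.

\begin{enumerate}
\item[(L1)] $\sigma$ is $G$-invariant, and $\pi\sigma((x,g),(y,h))$ is the image of $g^{-1}h$ in $B$.
\item[(L2)] $\sigma(f,f')\sigma(f',f'')=\sigma(f,f'')$ whenever the three frames lie at no more than two vertices, or at the vertices of a triangle in $\T$.
\item[(L3)] $\sigma(1,\gamma)=\gamma$ for all $\gamma\in\G$ with $|\gamma|\le\ell$.
\end{enumerate}

The existence of a lifting does not depend on the choice of representatives. Replacing $C$ by $u^{-1}Cu$ multiplies its cosets and frames by $u$ on the right, and $\sigma$ is then corrected by a fixed preimage of $u$ in $\G$.

An {\em edge} is a side of a triangle in $\T$, or a pair of distinct ordinary vertices $g$, $g\gamma$ with $|\gamma|\le\ell$. It suffices to define $\sigma$ on pairs of frames that lie on a common edge. Indeed, for any other orbit of vertices we may lift the generator of $C$ to $H$ arbitrarily. For any other orbit of pairs of vertices we may choose one value of $\sigma$ subject to (L1), and (L1), (L2) then determine the rest.

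We will show that every invariant set of at most $T$ orbits of triangles of $G_k$ has a lifting.

\section{Several Lemmas}

In this section $G=G_k$ and $\bar G=G_{k+1}$, and $\bar o$ is the image of $o$ in $\bar X$.

\begin{lemma}\label{L1}
There is a constant $\theta_0=O(1)$ such that the following hold in both $\dot X$ and $\bar X$.

$(a)$ If $(x|y)_v\ge100\delta$, then $\angle_v(x,y)\le\theta_0$.

$(b)$ If $g$ belongs to the coset $v$, then $p_v(go)=gc^j$ with $|j|\le\theta_0$, and $\angle_w(go,v)\le\theta_0$ for every apex $w\ne v$.

$(c)$ $\angle_v(o,\gamma o)\le\theta_0|\gamma|$ for $\gamma\in\G$.
\end{lemma}

\begin{proof}
In (a), the two points used to define $p_v(x)$ and $p_v(y)$ are less than $100\delta$ apart. So their directions are less than $\pi\sinh\rho$ apart, and (D2) applies.

In (b), we have $|go-gy_C|\le\rho/100$. Hence both $(go|gy_C)_v$ and $(go|v)_w$ exceed $\rho/2$, and we use (a).

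For $\gamma\in S$, part (c) follows from (a) and (D2). The general case follows by the triangle inequality.
\end{proof}

Call $h\in G$ {\em $\theta$-small} if $\angle_v(o,ho)\le\theta$ for all apexes $v$ of $\dot X$. Call $g\in\bar G$ {\em short} if $\angle_v(\bar o,g\bar o)\le n/20$ for all apexes $v$ of $\bar X$.

\begin{lemma}\label{L2}
Every short element $g$ has a unique $n/10$-small preimage $\kappa(g)\in G$, and the following hold.

$(a)$ If $g$, $h$ and $gh$ are short, then $\kappa(gh)=\kappa(g)\kappa(h)$.

$(b)$ Let $\la c\ra\in\C$ be a representative. Then $\bar c^{\,j}$ is short for $|j|\le n/30$. If $\bar c^{\,j}$ is short and $|j|<n/2$, then $\kappa(\bar c^{\,j})=c^j$.

$(c)$ If $\gamma\in\G$ and $|\gamma|\le\ell$, then the image of $\gamma$ in $\bar G$ is short, and $\kappa$ sends it to the image of $\gamma$ in $G$.
\end{lemma}

\begin{proof}
We first show that an $n/3$-small element $h\in K$ is trivial. Let $\omega$ be an almost geodesic path from $o$ to $ho$, and let $z,z'$ be the endpoints of a subpath of length at most $\rho/100$. We claim that
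\begin{equation}\label{loc}
|\bar z-\bar z'|\ge|z-z'|-600\delta .
\end{equation}

If $z$ is at distance at least $\rho/10$ from all apexes, this follows from (D4). Otherwise $z,z'\in\mathrm{B}(v,\rho/4)$ for an apex $v$, and we must bound $|z-uz'|$ from below for every nontrivial $u\in K$ fixing $v$. The bound is clear if $z$ or $z'$ is within $300\delta$ of $v$. If not, the inequality
$$
(z|o)_v+(z|ho)_v\ge|z-v|-\delta
$$
and Lemma~\ref{L1}(a) show that $p_v(z)$ is within $\theta_0$ steps of $p_v(o)$ or of $p_v(ho)$. The same holds for $z'$. Hence $\angle_v(z,z')\le n/3+2\theta_0$, and so $\angle_v(z,uz')\ge2n/3-2\theta_0$. Since $n$ is large, $|z-uz'|=|z-v|+|z'-v|\ge|z-z'|$. This proves \eqref{loc}.

Thus the image of $\omega$ is a $\rho/100$-local $(1,601\delta)$-quasi-geodesic. As $\rho\ge10^{10}\delta$, it can be closed only if its length is at most $\rho/100$. In that case $h=1$ by (D4).

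Now let $g$ be short. Lift a geodesic from $\bar o$ to $g\bar o$ to a path $\omega$ starting at $o$. The lift is unique until it reaches an apex. There we choose the outgoing radius that makes the least angle with the incoming one. The projection is $1$-Lipschitz and preserves the length of $\omega$, so $\omega$ is a geodesic. It ends at $ho$ for some preimage $h$ of $g$.

Suppose that $\angle_v(o,ho)>\theta_0$. Then $\omega$ has a point within $200\delta$ of $v$. Let $z,z'$ lie on $\omega$ at distance $\rho/10$ before and after this point. By Lemma~\ref{L1}(a),
$$
\angle_v(o,ho)=\angle_v(z,z')+O(1),\qquad
\angle_{\bar v}(\bar o,g\bar o)=\angle_{\bar v}(\bar z,\bar z')+O(1).
$$
If $\omega$ misses $v$, then $\angle_v(z,z')=O(1)$ by the description of the cone. If $\omega$ passes through $v$, then $\angle_v(z,z')=\angle_{\bar v}(\bar z,\bar z')+O(1)$ by our choice of the lift. Therefore $h$ is $(n/20+O(1))$-small, and hence $n/10$-small.

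A product of at most three $n/10$-small elements or their inverses is $n/3$-small. So the first part of the proof gives uniqueness and (a). By Lemma~\ref{L1}(b), the element $c^j$ has angle $|j|+O(1)$ at the apex over $Y_C$ and angle $O(1)$ at every other apex. The same is true of $\bar c^{\,j}$ if $|j|<n/2$. This gives (b). Part (c) follows from Lemma~\ref{L1}(c).
\end{proof}

From now on, $\bar\T$ is an invariant set of at most $T$ orbits of triangles of $\bar G$. We represent an ordinary vertex $\{g\}$ by the point $g\bar o$. We represent an ideal vertex $g\la c\ra$ by the attracting point of $gcg^{-1}$ in $\partial\bar X$. Distinct ideal vertices give distinct points. For an edge $e=xy$, put $\angle_v(e)=\angle_v(x,y)$.

\begin{lemma}\label{L3}
There are a number $\theta=O((\ell+T)64^T)$ and a $\bar G$-invariant rule declaring some apexes to be {\em marked} on each edge, with the following properties.

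$(a)$ If $v$ is marked on $e$, then $\angle_v(e)>\ell\theta_0$. If it is not, then $\angle_v(e)\le\theta$.

$(b)$ No apex is marked on exactly one side of a triangle in $\bar\T$.

$(c)$ Two edges with a common ideal endpoint $x$ have the same marked apexes in some neighborhood of $x$.
\end{lemma}

\begin{proof}
For a small absolute constant $\varepsilon>0$, the chain construction of visual metrics \cite[Chapter III.H.3]{BH} gives an invariant family of functions $d_v$ on pairs of points of $\bar X\cup\partial\bar X$. They are symmetric, satisfy the triangle inequality, and
$$
\tfrac12 e^{-\varepsilon(x|y)_v}\le d_v(x,y)\le e^{-\varepsilon(x|y)_v}\qquad(x\ne y).
$$
Put $\eta=\frac12e^{-100\varepsilon\delta}$. By Lemma~\ref{L1}(a), $d_v(x,y)\le\eta$ implies $\angle_v(x,y)\le\theta_0$.

We now join certain pairs $(xy,v)$ and $(xz,v)$ by a {\em link}, whose weight is $d_v(y,z)$. Links are of two kinds.

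Call $v$ {\em central} for a triangle $xyz\in\bar\T$ if all three products $(x|y)_v$, $(y|z)_v$, $(z|x)_v$ are at most $\rho/10$. Such an apex is within $\rho/5$ of the center of the triangle, so there is at most one. Suppose that $v$ is not central and $\angle_v(x,y)>\theta_0$. Then $(x|y)_v<100\delta$. By hyperbolicity, after interchanging $x$ and $y$ if necessary, $(x|z)_v<200\delta$. Hence $(y|z)_v>\rho/10$. We link $(xy,v)$ to $(xz,v)$.

The apexes in question lie within $200\delta$ of a side of the triangle and are $2\rho$-separated. Up to a bounded error, $(y|z)_v$ is the distance from $v$ to the center. So the weights of these links are dominated by a geometric series, and their sum over one triangle is $O(1)$.

For links of the second kind, choose a representative $x$ of each orbit of ideal endpoints of edges, and let $c_x$ generate its stabilizer. Let $e_1,\dots,e_r$ represent the $\la c_x\ra$-orbits of edges at $x$. For each $e\in\{e_2,\dots,e_r,c_xe_1\}$, link $(e_1,v)$ to $(e,v)$ whenever $v$ lies in a neighborhood $U_x$ of $x$ and one of $\angle_v(e_1)$, $\angle_v(e)$ exceeds $\theta_0$. The weights again decay geometrically as $v$ approaches $x$. Choose the neighborhoods $U_x$ so small that the sum of all these weights is at most $\eta$. Add all $\bar G$-translates of these links.

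Altogether, the sum of the weights over all orbits of links is $O(T)$. Along a single link, the angle changes by at most $\theta_0$.

Call two pairs $(e,v)$, $(e',v)$ {\em equivalent} if a chain of links joins them. In that case some chain that uses no orbit of links twice joins $(e,v)$ to a translate of $(e',v)$. This chain has weight $O(T)$. It can be split into $O(T)$ blocks, each of which is a single link or has weight at most $\eta$. Along a block of the latter type, each of the two endpoints of the edge moves by at most $\eta$ with respect to $d_v$. Thus the angle changes by at most $2\theta_0$ along every block. It follows that equivalent pairs have angles differing by at most some $\theta_1=O(\ell+T)$. We take $\theta_1\ge\ell\theta_0$.

There are at most $3T$ orbits of pairs $(e,v)$ in which $e$ is a side of a triangle and $v$ is central for that triangle. Hence one of the $3T+1$ numbers $\theta=2\cdot4^i\theta_1$, $0\le i\le3T$, is such that none of these pairs has its angle in $(\theta/4,\theta]$. Declare $v$ marked on $e$ if $(e,v)$ is equivalent to a pair with angle greater than $\theta$.

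A marked pair has angle greater than $\theta-\theta_1\ge\theta/2\ge\ell\theta_0$, which proves (a). Suppose that $v$ is marked on a side of a triangle. If $v$ is not central, a link of the first kind marks it on a second side. If $v$ is central, the triangle inequality gives a second side with angle greater than $\theta/4$. That angle then exceeds $\theta$, so $v$ is marked there too. This proves (b).

Part (c) holds for the pairs of edges used in links of the second kind, and for their translates. Any two edges at $x$ are connected by a finite sequence of such pairs, so (c) holds in general.
\end{proof}

The apexes marked on an edge $xy$ lie within $200\delta$ of a geodesic $[x,y]$ and are $2\rho$-separated. They are therefore linearly ordered along it, and they can accumulate only at an ideal endpoint. The {\em nodes} of the edge are its marked apexes together with those endpoints at which marked apexes do not accumulate. By Lemma~\ref{L3}(c), whether a vertex is a node does not depend on the edge. Put $\theta'=\theta+2\theta_0$. Since
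$$
T(\ell+T)\,27^T\,64^T=O(\ell\,2^{11T}),
$$
we can choose $n_0$ so that
\begin{equation}\label{big}
n>100\,T\,27^T\theta' .
\end{equation}

\begin{lemma}\label{L4}
$(a)$ If $a,b$ are consecutive nodes of an edge, then $\angle_w(a,b)\le\theta'$ for every apex $w\ne a,b$.

$(b)$ If an ideal vertex $x$ is a node, then there is $g\in\bar G$ such that $\angle_w(g\bar o,x)\le\theta'$ for every apex $w$.

$(c)$ Let $x_1x_2x_3\in\bar\T$. There are nonempty lists $L_1,L_2,L_3$ of nodes, with last terms $a_1,a_2,a_3$, such that one of the following holds.
\begin{enumerate}
\item[(I)] There is an apex $v$ such that the nodes of each side $x_ix_j$ are, in order, $L_i$, then $v$, then $L_j$ reversed.
\item[(II)] The nodes of each side $x_ix_j$ are, in order, $L_i$ and then $L_j$ reversed.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Let the edge be $xy$, with $a$ before $b$, and suppose that $\angle_w(a,b)>\theta_0$. Then $w$ is within $200\delta$ of $[a,b]$ and at distance at least $\rho$ from $a$ and $b$. So $w$ lies along $[x,y]$ strictly between $a$ and $b$. In particular, $w$ is not marked, and both $(x|a)_w$ and $(b|y)_w$ exceed $100\delta$. Hence $\angle_w(a,b)\le\angle_w(x,y)+2\theta_0\le\theta'$.

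(b) Take an edge $yx$ and a point of $[y,x]$ that lies far beyond all marked apexes and in the image of $X$. Let $g\bar o$ be within $\rho/100$ of this point. If $\angle_w(g\bar o,x)>\theta_0$, then, as in (a), the apex $w$ lies along $[y,x]$ beyond $g\bar o$. It is not marked, and $(y|g\bar o)_w\ge100\delta$. So $\angle_w(g\bar o,x)\le\theta+\theta_0$.

(c) Approximate the triangle by a tripod. An apex marked on both sides at $x_i$ lies within $1000\delta$ of the leg ending at $x_i$. An apex marked on all three sides lies near the center, and there is at most one. If it exists, call it $v$.

Let $L_i$ consist of $x_i$, if this vertex is a node, followed by the apexes that are marked only on the two sides at $x_i$. If $x_i$ is not a node, then $L_i$ is infinite in the direction of $x_i$, by Lemma~\ref{L3}(c). By Lemma~\ref{L3}(b), every marked apex is $v$ or belongs to one of the lists. Since apexes are $2\rho$-separated, they occur along each side in the order stated.
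\end{proof}

\begin{lemma}\label{L5}
Consider at most $3T$ linear equations $\sum_j d_{ij}\xi_j=s_i$ with integer coefficients, where $\sum_j|d_{ij}|\le3$ and $|s_i|\le\theta'$. Let $(\bar\xi_j)$ be a solution in $\Z/n\Z$. Then there are an abelian group $M$ containing an infinite cyclic subgroup $\la c\ra$ of index at most $N$, a homomorphism $\mu:M\to\Z/n\Z$ with $\mu(c)=1$, and elements $\xi_j\in M$ such that
$$
\sum_jd_{ij}\xi_j=s_ic,\qquad\mu(\xi_j)=\bar\xi_j .
$$
\end{lemma}

\begin{proof}
For an unknown that occurs in no equation we can take a multiple of $c$, so assume that there are finitely many unknowns. Every minor of $D=(d_{ij})$ has absolute value at most $3^{3T}=N$. Let $P$ be the abelian group with generators $c,\xi_j$ and relations $\sum_jd_{ij}\xi_j=s_ic$. The given solution defines $\mu:P\to\Z/n\Z$ with $\mu(c)=1$.

Suppose that $c$ has finite order. Then $\sum u_is_i\ne0$ for some vector $u$ with $uD=0$. By Cramer's rule, the rational solutions of $uD=0$ are spanned by integer vectors whose entries have absolute value at most $N$. So we may assume that $u$ is such a vector. Then $0<|\sum u_is_i|\le3TN\theta'<n$ by \eqref{big}. But the existence of a solution modulo $n$ gives $\sum u_is_i\equiv0\pmod n$. This contradiction shows that $c$ has infinite order.

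The order of the torsion subgroup of $P/\la c\ra$ divides a nonzero minor of $D$, or equals $1$, so it is at most $N$. Let $M$ be the preimage of this subgroup. Then $P=M\oplus\Z^r$ for some $r$. Send each basis element of $\Z^r$ to a multiple of $c$ with the same image under $\mu$. This gives a retraction $P\to M$ that preserves $\mu$, and the images of the $\xi_j$ are as required.
\end{proof}

\begin{lemma}\label{L6}
If every invariant set of at most $T$ orbits of triangles of $G$ has a lifting, then $\bar\T$ has a lifting.
\end{lemma}

\begin{proof}
{\em Frames at nodes.} By Lemma~\ref{L4}(b), we may choose the representatives in $\bar G$ so that, whenever the vertex $x=\bar C$ is an ideal node, $\angle_w(\bar o,x)\le\theta'$ for all $w$. Then $\angle_w(\bar o,g\bar o)\le2\theta'$ for all $g\in\bar C$. So all elements of $\bar C$ are short, and $\kappa$ embeds $\bar C$ in $G$.

Every node $a$ is a left coset of a subgroup $\bar C_a$ of $\bar G$. Define $C_a\le G$ as follows. It is trivial if $a$ is ordinary, it is $\kappa(\bar C_a)$ if $a$ is ideal, and it is the corresponding representative in $\C$ if $a$ is an apex. The nontrivial groups $C_a$ are maximal infinite cyclic subgroups of $G$, and distinct ones are not conjugate. For ideal nodes this is seen by projecting to $\bar G$. We use these groups as representatives in $G$.

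A frame at a node $a$ is a pair $(a,g)$ with $g\in a$. Call frames $(a,g)$ and $(b,h)$ {\em close} if $g^{-1}h$ is short. For consecutive nodes $a,b$, put $f(a,b)=(a,p_a(b))$ if $a$ is an apex. Otherwise let $f(a,b)$ denote any frame at $a$.

The frames $f(a,b)$ and $f(b,a)$ are close. Moreover, in case (II) of Lemma~\ref{L4}(c), all the frames $f(a_i,a_j)$ are pairwise close. To see this, let $w$ be any apex and let $(a,g)$ be one of the frames in question. If $w\ne a$, then $\angle_w(g\bar o,a)\le\theta'$. If $w=a$, then $\angle_w(g\bar o,b)\le\theta_0$ for one of the other nodes $b$. Both estimates follow from Lemma~\ref{L1}(b) and our choice of representatives. By Lemma~\ref{L4}(a), any two of the nodes under consideration that differ from $w$ make an angle of at most $\theta'$ at $w$. So all angles between the points $g\bar o$ are at most $3\theta'\le n/20$.

\smallskip
{\em The triangles of $G$.} Let $(a_i,g_i)$ be finitely many pairwise close frames. Associate with them the frames
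$$
(h_iC_{a_i},h_i),\qquad h_i=\kappa(g_1^{-1}g_i),
$$
of $G$. By Lemma~\ref{L2}, frames at the same node go to frames at the same vertex, and a different choice of the first frame changes the result by a translation. Frames at different nodes go to frames at different vertices, as we see by projecting to $\bar G$.

In particular, each triangle of type (II) determines one $G$-orbit of triangles, coming from the frames $f(a_i,a_j)$. Let $\T$ be the union of these orbits. There are at most $T$ of them, so $\T$ has a lifting $(H,\sigma)$.

For close frames $f=(a,g)$ and $f'=(b,h)$, put
$$
\tau(f,f')=\sigma\big((C_a,1),(\tilde gC_b,\tilde g)\big),\qquad\tilde g=\kappa(g^{-1}h).
$$
The function $\tau$ is $\bar G$-invariant and projects to the image of $g^{-1}h$ in $B$. It satisfies
\begin{equation}\label{tau}
\tau(f,f')\tau(f',f'')=\tau(f,f'')
\end{equation}
for pairwise close frames at no more than two nodes. It also satisfies \eqref{tau} for any three of the frames $f(a_i,a_j)$ of a triangle of type (II).

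\smallskip
{\em The exponents.} Fix an orbit of apexes, with representative $C=\la c\ra\in\C$. Introduce an unknown $\xi(a,v,b)$ for each $\bar G$-orbit of triples of consecutive nodes with $v$ in this orbit, using the convention $\xi(b,v,a)=-\xi(a,v,b)$. The convention is consistent because the stabilizer of $v$ has odd order and so cannot interchange $a$ and $b$.

For each orbit of triangles of type (I) whose apex $v$ is in the given orbit, impose the equation
\begin{equation}\label{E1}
\xi(a_1,v,a_2)+\xi(a_2,v,a_3)+\xi(a_3,v,a_1)=0 .
\end{equation}
For each orbit of triangles of type (II), and each $i$ such that $a_i$ is an apex in the given orbit, let $a_i'$ be the predecessor of $a_i$ in $L_i$. Let $j,l$ be the other two indices, and impose the equation
\begin{equation}\label{E2}
\xi(a_i',a_i,a_l)-\xi(a_i',a_i,a_j)=s,\qquad\text{where }\ p_{a_i}(a_l)=p_{a_i}(a_j)\bar c^{\,s}.
\end{equation}
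Since $a_j,a_l$ are consecutive nodes, Lemma~\ref{L4}(a) allows us to take $|s|\le\theta'$.

There are at most $3T$ equations. They have a solution modulo $n$, defined by $p_v(b)=p_v(a)\bar c^{\,\bar\xi(a,v,b)}$. Let $M$, $\mu$ and $\xi(a,v,b)\in M$ be given by Lemma~\ref{L5}.

Put $\tilde c=\sigma((C,1),(C,c))\in H$. By (D1) and (D4), $\pi(\tilde c)$ has order $n$. A finite subgroup of an $N$-tower is conjugate into one of the groups $M_i$, so it has order at most $N<n$. Hence $\tilde c$ has infinite order, and we may amalgamate $H$ with $M$ by identifying $\tilde c$ with $c$. Do this in turn for each of the finitely many orbits of apexes. The result is an $n$-admissible $N$-tower $H'$.

We now write $\xi(a,v,b)$ multiplicatively, as an element of $H'$. It projects to the image of $p_v(a)^{-1}p_v(b)$ in $B$. By Lemma~\ref{L2}(b), equation \eqref{E2} becomes
\begin{equation}\label{E3}
\xi(a_i',a_i,a_l)=\xi(a_i',a_i,a_j)\,\tau\big(f(a_i,a_j),f(a_i,a_l)\big).
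\end{equation}

\smallskip
{\em The lifting.} To an oriented edge, with nodes $\dots,a,v,b,\dots$, assign the sequence of frames
$$
\dots,\ f(a,v),\ f(v,a),\ f(v,b),\ f(b,v),\ \dots
$$
A marked apex contributes two frames, and an endpoint that is a node contributes one. Label the step from $f(v,a)$ to $f(v,b)$ by $\xi(a,v,b)$. Label each step between different nodes by the value of $\tau$. The {\em transport} between two frames of the sequence is the product of the intervening labels. Transport is $\bar G$-invariant, is inverted when the edge is reversed, and has the projection to $B$ required by (L1).

If a vertex $x$ is a node, define $\bar\sigma=\tau$ on pairs of frames at $x$.

Suppose that $x$ is an endpoint of an edge but not a node. Let $c_x$ be the generator of its stabilizer that has $x$ as its attracting point. By Lemma~\ref{L3}(c), the sequences of frames of any two edges at $x$ agree near $x$. In particular, $c_x$ shifts this common part toward $x$. Choose a frame $(v,g)$ far out in it. We may choose the representative for the orbit of $x$ so that $x$ is the coset $\la c_x\ra g$. For all large $j$, identify the frame $(x,c_x^jg)$ with the frame $(c_x^jv,c_x^jg)$ of the sequence. The transport $t_x$ from the $j$th of these frames to the next does not depend on the edge or on $j$, provided $j$ is large. Put
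$$
\bar\sigma\big((x,c_x^ig),(x,c_x^jg)\big)=t_x^{\,j-i}\qquad(i,j\in\Z).
$$
Make these choices for one vertex in each orbit, and translate them to the others.

For an edge $xy$, define $\bar\sigma$ on a frame at $x$ and a frame at $y$ to be the transport between them. At an endpoint that is not a node, this makes sense for the frames with large $j$, and we extend it to all $j$ by means of powers of $t_x$. By construction and by \eqref{tau}, the function $\bar\sigma$ satisfies (L1). It also satisfies (L2) for frames on a single edge.

By Lemmas~\ref{L1}(c) and \ref{L3}(a), an edge joining $1$ to $\gamma$, where $|\gamma|\le\ell$, has no marked apexes. So (L3) follows from Lemma~\ref{L2}(c) and from (L3) for $\sigma$.

It remains to check (L2) for a triangle $x_1x_2x_3\in\bar\T$. It is enough to do so for one frame $f_i$ at each $x_i$. If $x_i$ is not a node, take $f_i$ far out in the part of the sequence that comes from $L_i$.

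In case (I), the transport $P_i$ from $f_i$ to $f(v,a_i)$ is the same along both sides at $x_i$. Thus
$$
\bar\sigma(f_i,f_j)=P_i\,\xi(a_i,v,a_j)\,P_j^{-1}.
$$
The product of these elements around the triangle is trivial by \eqref{E1}.

In case (II), write $f_{ij}=f(a_i,a_j)$. If $a_i=x_i$, take $f_{ij}=f_i$. Let $P_{ij}$ be the transport from $f_i$ to $f_{ij}$ along $x_ix_j$. Then
$$
\bar\sigma(f_i,f_j)=P_{ij}\,\tau(f_{ij},f_{ji})\,P_{ji}^{-1},\qquad
P_{il}=P_{ij}\,\tau(f_{ij},f_{il}).
$$
The second equality is trivial if $a_i=x_i$, and otherwise it follows from \eqref{E3}. Therefore $\bar\sigma(f_1,f_2)\bar\sigma(f_2,f_3)\bar\sigma(f_3,f_1)$ is conjugate to
$$
\tau(f_{12},f_{21})\,\tau(f_{21},f_{23})\,\tau(f_{23},f_{32})\,\tau(f_{32},f_{31})\,\tau(f_{31},f_{13})\,\tau(f_{13},f_{12}).
$$
This product is trivial by \eqref{tau}. Hence $(H',\bar\sigma)$ extends to a lifting of $\bar\T$.
\end{proof}

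\section{Proof of Theorem}

\begin{lemma}\label{L7}
For every $k\ge0$, every invariant set of at most $T$ orbits of triangles of $G_k$ has a lifting.
\end{lemma}

\begin{proof}
For $k=0$, take $H=\G$ and $\sigma((x,g),(y,h))=g^{-1}h$. The inductive step is Lemma~\ref{L6}.
\end{proof}

\begin{proof}[Proof of Theorem]
Since $B$ is the direct limit of the groups $G_k$, a solution of a finite system in $B$ is the image of a solution in some $G_k$. Each equation then becomes an equality $g_1g_2g_3=1$ in $G_k$. Let $\T$ consist of the orbits of those triples $\{1,g_1,g_1g_2\}$ that have three distinct elements. By Lemma~\ref{L7}, $\T$ has a lifting $(H,\sigma)$.

Put $\tilde g=\sigma(1,g)$ for $g\in G_k$. By (L1) and (L2), the map $g\mapsto\tilde g$ respects inverses, and
$$
\tilde g_1\tilde g_2\tilde g_3=\sigma(1,g_1)\,\sigma(g_1,g_1g_2)\,\sigma(g_1g_2,1)=1
$$
for each equation. By (L3), this map sends each coefficient to itself. We obtain a solution in $H$, and by (L1) it projects to the given one.
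\end{proof}

\begin{proof}[Proof of Corollary~\ref{C1}]
By the Theorem, $\Sigma$ is solvable in $\G/\G^n$ if and only if it is solvable in an $N$-tower that can be made $n$-admissible. Let $M\supseteq\la c\ra$ be one of the abelian groups of a tower, and put $E=\mathrm{Ext}(M/\la c\ra,\Z)$. This is a finite group of order at most $N$. The map $c\mapsto1\in\Z/n\Z$ extends to $M$ exactly when the class of the extension $M$ lies in $nE$. The subgroup $nE$ depends only on $\gcd(n,N!)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{C2}]
Put $A=\Z[1/N!]$. The group $B$ has unique $q$th roots for all $q\le N$, so $\G\to B$ extends to $\G^A$. Let $H$ be an $n$-admissible $N$-tower. Each $M_i$ has a homomorphism $\nu_i:M_i\to A$ with $\nu_i(c_i)=1$. Since the index of $\la c_i\ra$ is coprime to $n$, the reduction of $\nu_i$ modulo $n$ is $\mu_i$. The rule $\psi(x)=\psi(c_i)^{\nu_i(x)}$ for $x\in M_i$ extends the natural map $\G\to\G^A$ to a homomorphism $\psi:H\to\G^A$ that is compatible with the maps to $B$. Hence every solution in $B$ lifts to $\G^A$, and so gives a solution in $\G^{\Q}$.

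Conversely, $\G^{\Q}$ is the direct limit of the groups $\G^{\Z[1/d]}$. A system solvable in $\G^{\Q}$ is therefore solvable in one of these groups, and hence in $\G/\G^p$ for all large primes $p$. By Corollary~\ref{C1}, it is solvable in $B$.

Finally, solvability of finite systems of equations in $\G^{\Q}$ is decidable. This was proved by Kharlampovich and Myasnikov \cite{KM98} for free groups, and by Kharlampovich, Lioutikova and Myasnikov \cite{KLM99} for torsion-free hyperbolic groups.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{C3}]
An existential sentence is a finite disjunction of sentences asserting that a $(T,\ell)$-system has a solution in which certain unknowns are nontrivial. So it suffices to consider one such assertion.

Suppose that it holds in $B(m,p)$ for a sufficiently large prime $p$. By Corollary~\ref{C2}, the solution lifts to $F_m^A$, where $A=\Z[1/N!]$, and nontrivial elements have nontrivial lifts. The natural map $F_m^A\to F_m^{\Q}$ is injective \cite{MR96}. Hence the assertion holds in $F_m^{\Q}$.

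Conversely, take a suitable solution in $F_m^{\Q}$. It comes from a solution in $F_m^{\Z[1/d]}$ for some $d$. By a theorem of Jaikin-Zapirain \cite{JZ}, the group $F_m^{\Q}$ is residually torsion-free nilpotent. Hence, for some $r$, the finitely many elements required to be nontrivial survive in the free nilpotent $\Q$-group of class $r$.

That group embeds, by the Magnus map $x_i\mapsto1+t_i$, in the group of units of the free algebra $\Q\la t_1,\dots,t_m\ra$ truncated above degree $r$. The images of our elements have coefficients in $\Z[1/d]$ and remain different from $1$ modulo all large primes $p$. If $p>r$ and $p\nmid d$, then the truncated series over $\Z/p\Z$ with constant term $1$ form a group of exponent $p$. So the Magnus map modulo $p$ factors through $B(m,p)$. Thus the assertion holds in $B(m,p)$ for all large $p$.
\end{proof}

We close by noting what is not proved here. The Theorem concerns systems whose number of equations is at most a constant multiple of $\log n$, and the example in Sect.~1 shows that its conclusion fails beyond that range. The relations that witness the surjectivity of an endomorphism of $B(m,n)$ can be arbitrarily long. Therefore our argument does not decide the question, recorded in \cite{IS}, of whether $B(m,n)$ is hopfian.

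\end{document}
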